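\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{obs}[thm]{Observation}

\newcommand{\C}{\mathbb C}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\cH}{\mathcal H}
\newcommand{\M}{\mathbf M}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\sg}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\tm}{\tilde m}

\begin{document}

\title[Conformal measures of minimal exponent]{Conformal measures of minimal exponent:\\ dimension zero, atoms and non-uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study conformal measures whose exponent is minimal and equal to the Hausdorff dimension of the Julia set. Our main result is that there are quadratic polynomials for which such a measure is unique, atomless and supported on the conical Julia set, and yet has Hausdorff dimension zero. This answers a question of Przytycki and Rivera-Letelier. We also show that for every $t\in(1,2)$ there is a cubic polynomial with Julia set of dimension $t$ that has two mutually singular measures of this kind, one of them purely atomic. This answers a question of Graczyk and Smirnov. Both results come from a tightness estimate at a critical point whose threshold exponent can be prescribed.
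\end{abstract}

\maketitle

\section{Introduction}

Every rational map has a conformal measure on its Julia set \cite{su}, and the least possible exponent is the hyperbolic dimension \cite{du2,p}. Suppose that this exponent is also the Hausdorff dimension of the Julia set. A conformal measure with this exponent is then the natural substitute for the Hausdorff measure, and following \cite{gs} we call it \emph{geometric}. Such measures are well understood when the map has some expansion. This is the case for geometrically finite maps \cite{du1,mc1}, under a summability condition \cite{gs}, for topological Collet--Eckmann maps \cite{prl}, and for backward contracting maps that expand away from their critical points \cite{rs}. In all these classes the geometric measure is unique, has no atoms, is supported on the conical Julia set, and has the same Hausdorff dimension as the Julia set. Feigenbaum maps are treated in \cite{al}, and \cite{u} is a survey.

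Much less is known without an expansion hypothesis. Przytycki and Rivera-Letelier \cite[\S1.6]{prl} raised the question whether a conformal measure supported on the conical Julia set must at least have positive Hausdorff dimension. Graczyk and Smirnov \cite[\S1.2]{gs} raised the question whether a geometric measure must be unique and atomless. To our knowledge both questions have remained open. In the present paper we answer them in the negative.

We write $\M$ for the Mandelbrot set. A \emph{gauge} is a continuous increasing function $\varphi$ with $\varphi(0)=0$, and $\cH^\varphi$ is the associated Hausdorff measure.

\begin{thm}\label{thmA}
For every gauge $\varphi$ there is $\la\in\partial\M$ such that the Julia set of $z^2+\la$ has Hausdorff dimension $h\in(1,2)$ and carries an $h$--conformal measure $m$ with the following properties.
\begin{itemize}
\item[(a)] The measure $m$ is supported on the conical Julia set. It is the only conformal measure of minimal exponent, and it is atomless and ergodic.
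\item[(b)] There is a Borel set $Y$ with $m(Y)=1$ and $\cH^\varphi(Y)=0$.
\end{itemize}
Such parameters are dense in $\partial\M$, and the corresponding values of $h$ are dense in $(1,2)$.
\end{thm}

For $\varphi(r)=1/\log(1/r)$ we get $\HD(m)=0$. Notice that, by (a), almost every point is the center of arbitrarily small discs whose measure is comparable to the $h$-th power of their radius. Our method does not allow us to prescribe $h$ exactly in Theorem~\ref{thmA}. It does in the second result.

\begin{thm}\label{thmB}
For every $t\in(1,2)$ there is a cubic polynomial $f(z)=\la z(z-1)^2$ such that
\begin{itemize}
\item[(a)] the hyperbolic dimension and the Hausdorff dimension of its Julia set are both equal to $t$;
\item[(b)] $f$ has two mutually singular $t$--conformal measures on its Julia set, one of which is purely atomic.
\end{itemize}
\end{thm}

Maps all of whose conformal measures are atomic are mentioned in \cite[\S1.2]{prl}, with reference to \cite{u}. For the exponent $2$, convergent Poincar\'e series, and hence atomic measures, can be obtained from the area estimate. The point of Theorem~\ref{thmB} is that the measures are geometric, that there are two of them, and that $t<2$. We use two critical points since for large classes of unicritical polynomials every conformal measure is ergodic \cite{pra}.

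Our main estimate resembles the way in which Mayer and Urba\'nski \cite{mu} control the conformal mass of a logarithmic tract of a sub-hyperbolic meromorphic function of order $\rho$. They pull annuli back along the expanding orbit of the asymptotic value and lift them to the tract. The mass of the tract then becomes a series over inverse branches, which converges exactly above the threshold $2\rho/(\rho+1)$. Their exponent lies strictly above this threshold. From this they deduce that the approximating measures are tight at the singularity, that the limit has no atom there, and eventually Bowen's formula.

We create, at a critical point of a polynomial, a region whose mass is governed in the same way by a threshold, but where \emph{the threshold is any number we choose}. This is Proposition~\ref{main}, the most involved part of the paper. If the threshold is chosen slightly above the dimension of the unperturbed map, then it becomes, in the limit, the minimal exponent, and a small amount of mass collapses onto the critical point. A Baire category argument repeats this at infinitely many scales.

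Several ingredients are borrowed. The rescaling of \S\ref{sec:resc} is the one that produces small Mandelbrot sets near Misiurewicz points \cite{ee,mc2}, and the parameters we select lie in their decorations, studied in \cite{kk}. Deducing convergence of dimensions from the absence of atoms in a limit measure is the method of \cite{mc1,r,gs}. Large thresholds are supplied by Shishikura's theorem \cite{sh}. Repeated perturbations of Misiurewicz maps were used in \cite{hk,ta} to produce maps with irregular statistics.

\section{The two families and definitions}

\subsection{Definitions}
Let $f$ be a polynomial with Julia set $J$ and filled Julia set $K$. Discs $D(z,r)$ and derivatives are Euclidean. Using the spherical metric would only multiply conformal measures by a positive continuous density. We write $X\preceq Y$ if $X/Y$ is bounded above, and $X\asymp Y$ if it is bounded above and away from zero.

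A probability measure $m$ on $K$ is \emph{$t$--conformal} if
$$
m(f(E))=\int_E|f'|^t\,dm
$$
for every Borel set $E$ on which $f$ is injective. All the maps in our theorems have $K=J$. The dimension $\HD(m)$ is the infimum of the Hausdorff dimensions of the sets of full measure. A point $z\in J$ is \emph{conical} if, for some $r>0$ and infinitely many $n$, the map $f^n$ sends a neighborhood of $z$ biholomorphically onto $D(f^n(z),r)$. The \emph{hyperbolic dimension} $h(f)$ is the supremum of the dimensions of the compact forward invariant sets on which $f$ is expanding. Thus $h(f)\le\HD(J)$.

\begin{fact}[\cite{du2,p,sh}]\label{f1}
The number $h(f)$ is the least exponent of a conformal measure on $J$. An expanding invariant set persists under small holomorphic perturbations of the map in a neighborhood of it, and its dimension varies continuously. In particular $h(f)$ is lower semicontinuous in $f$.
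\end{fact}

The next lemma is known \cite{dmnu,mc1}. We recall the argument.

\begin{lem}\label{conical}
Let $m$ be a $t$--conformal measure supported on the conical set. Then $t=h(f)$, and $m$ is atomless, ergodic, and the only $t$--conformal measure on $J$.
\end{lem}

\begin{proof}
At a conical point $z$, Koebe's theorem gives radii $r_j\to0$ such that $m'(D(z,r_j))\asymp r_j^s$ for every $s$--conformal measure $m'$ on $J$, with constants depending on $z$ and $m'$. So $m$ has no atoms. By Besicovitch's differentiation theorem, $m'(D(z,r))/m(D(z,r))$ has a finite limit for $m$--almost every $z$. This forces $s\ge t$. If $s=t$ the limit is positive, and so $m\ll m'$.

Applied to the normalized restrictions of $m$ to completely invariant sets, this gives ergodicity. Applied to the singular part of a $t$--conformal measure $m'$ with respect to $m$, it shows that this part vanishes. Then $dm'/dm$ is invariant, hence constant.
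\end{proof}

Put $P_b(w)=w^2+b$.

\begin{fact}\label{f2}
For every $\tau\in(0,2)$ there is $b_0\notin\M$ such that the Julia set of $P_{b_0}$ has Hausdorff dimension $\tau$.
\end{fact}

Indeed, $\C\setminus\M$ is connected \cite{dh} and consists of hyperbolic parameters. On this set the dimension is continuous, and it tends to $0$ as $b\to\infty$. Shishikura \cite{sh} proved that $\partial\M$ contains parameters with hyperbolic dimension $2$. By Fact~\ref{f1} there are parameters outside $\M$ with dimension arbitrarily close to $2$.

\subsection{Misiurewicz parameters}
We treat simultaneously the families
\begin{align*}
f_\la(z)&=z^2+\la, && \la\in\C, && \om=0,\\
f_\la(z)&=\la z(z-1)^2, && |\la|>1, && \om=1/3 .
\end{align*}
In both, $\om$ is a simple critical point, and it escapes to infinity when $\la$ is large. In the cubic family the other critical point is $1$, and it is mapped to the repelling fixed point $0$. We write $J_\la$, $K_\la$ and $h(\la)$ for the objects associated with $f_\la$. The set $K_\la$ depends upper semicontinuously on $\la$.

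\begin{dfn}
A parameter $\la$ is called Misiurewicz if some iterate of $f_\la$ maps $\om$ to a repelling periodic point and none of the points $f_\la^n(\om)$, $n\ge1$, is critical.
\end{dfn}

Examples are $\la=-2$ in the quadratic family and $\la=9$ in the cubic family. Their Julia sets are $[-2,2]$ and $[0,4/3]$, so $h(\la)=1$ in both cases. Quadratic Misiurewicz parameters form a dense subset of $\partial\M$.

\begin{fact}[\cite{du1,mc1}]\label{f3}
Let $\la$ be Misiurewicz. Then $K_\la=J_\la$ and $1\le h(\la)=\HD(J_\la)<2$. There is a unique $h(\la)$--conformal measure $m_\la$. It is atomless and equivalent to an ergodic invariant probability measure. Every conformal measure with exponent $t>h(\la)$ is carried by the backward orbits of the critical points.
\end{fact}

Let $\la$ be Misiurewicz and let $c$ be a critical point. A small disc about $c$ misses the postcritical set, so all its pullbacks are univalent. Koebe's theorem and the conformality of $m_\la$ give
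$$
\sum_{f_\la^n(z)=c}|(f_\la^n)'(z)|^{-h(\la)}\preceq1 ,
$$
and these derivatives grow exponentially with $n$ because $f_\la$ is sub-hyperbolic. Hence, for $t>h(\la)$, the measure
$$
\sum_{n\ge0}\ \sum_{f_\la^n(z)=c}|(f_\la^n)'(z)|^{-t}\,\delta_z
$$
is finite. Its normalization $\nu^c_{\la,t}$ is $t$--conformal, and it has an atom at $c$ and at no other critical point. Fact~\ref{f3} now yields the following.

\begin{obs}\label{atomic}
If $\la$ is Misiurewicz and $t>h(\la)$, then every $t$--conformal measure of $f_\la$ is a convex combination of the measures $\nu^c_{\la,t}$.
\end{obs}

\subsection{First observations}
Let $m$ be $t$--conformal and let $g$ be an iterate of $f_\la$. For every Borel set $E$ that contains no critical point of $g$,
\begin{equation}\label{basic}
m(E)=\int_{g(E)}\ \sum_{z\in E,\ g(z)=y}|g'(z)|^{-t}\,dm(y).
\end{equation}
In the rest of the paper exponents range over compact subsets of $(0,\infty)$, and constants are uniform on such sets.

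\begin{lem}\label{limit}
Let $\la_n\to\la$ and $t_n\to t$, and let $m_n$ be $t_n$--conformal for $f_{\la_n}$. Then every weak limit $m$ of $(m_n)$ is $t$--conformal for $f_\la$.
\end{lem}

\begin{proof}
The measure $m$ is supported on $K_\la$. The conformality relation passes to the limit on discs where $f_\la$ is injective. It remains to check that $m(\{f_\la(c)\})=0$ for each critical point $c$. We have $m_n(f_{\la_n}(D(c,r)))\preceq r^{t_n}$, and for large $n$ this image contains a fixed neighborhood of $f_\la(c)$. Letting $n\to\infty$ and then $r\to0$ gives the claim.
\end{proof}

\begin{obs}\label{rep}
Let $a(\la)$ be the continuation of a repelling periodic point. Then, locally uniformly in $\la$, every $t$--conformal measure satisfies $m(D(a(\la),r))\preceq r^t$ for all $r>0$.
\end{obs}

Indeed, a small disc $D(a(\la),r)$ is mapped injectively by a suitable iterate with derivative $\asymp1/r$, and the total mass is $1$.

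\begin{obs}\label{fold}
Suppose that the iterate $g$ is at most two-to-one on $D(c,r_+)$ and satisfies $C_0^{-1}|z-c|\le|g'(z)|\le C_0|z-c|$ there. Let $0\le r_-<r_+$. If
$$
m\bigl(D(g(c),C_0s^2)\bigr)\le\Theta s^{2t}\qquad\text{for }r_-<s\le r_+,
$$
then $m(\{r_-<|z-c|<r_+\})\preceq\Theta\, r_+^t$, with a constant depending only on $C_0$ and $t$.
\end{obs}

Indeed, by \eqref{basic} the annulus $\{s/2\le|z-c|<s\}$ has measure at most $2(2C_0)^t\Theta s^t$. It suffices to sum over $s=2^{-i}r_+$.

In the cubic family we can apply these two observations to the fixed point $0$ and the critical point $1$. Locally uniformly in $\la$, every $t$--conformal measure satisfies
\begin{equation}\label{one}
m\bigl(D(1,r)\setminus\{1\}\bigr)\preceq r^t .
\end{equation}

\section{A singularity with prescribed threshold}

The main result of this section says that near the free critical point an estimate like \eqref{one} survives exactly as long as the exponent exceeds a threshold of our choice.

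\begin{prop}\label{main}
Let $\la_0$ be a Misiurewicz parameter in either family and let $0<\tau<2$. There are Misiurewicz parameters $\la_n\to\la_0$ with the following properties.
\begin{itemize}
\item[(a)] $\liminf_{n\to\infty} h(\la_n)\ge\tau$.
\item[(b)] For every compact interval $I\subset(\tau,\infty)$ there are $C>0$ and $\e_n\to0$ such that every conformal measure $m$ of $f_{\la_n}$ with exponent $t\in I$ and with $m(\{\om\})=0$ satisfies
$$
m(D(\om,r))\le Cr^t+\e_n\qquad\text{for all }r>0 .
$$
\end{itemize}
\end{prop}

The proof occupies the next three subsections. We fix $b_0\notin\M$ as in Fact~\ref{f2}.

\subsection{The rescaled return map}\label{sec:resc}
Let $f_{\la_0}^k(\om)$, $k\ge1$, be a repelling periodic point of period $q$. Denote its continuation by $a(\la)$ and the multiplier by $\mu(\la)$, and put $\mu_0=\mu(\la_0)$. Let $\psi_\la$ be the entire linearizing map,
$$
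f_\la^q(\psi_\la(x))=\psi_\la(\mu(\la)x),\qquad\psi_\la(0)=a(\la),\qquad\psi_\la'(0)=1 .
$$
For $(\la,u)$ near $(\la_0,0)$ write
$$
f_\la^{k-1}(f_\la(\om)+u)=\psi_\la(\xi(\la,u)),
$$
where $\xi$ is holomorphic and $\xi(\la_0,0)=0$. The orbit of $f_{\la_0}(\om)$ contains no critical point, so $B=\partial_u\xi(\la_0,0)\ne0$. The function $\xi(\la,0)$ is not identically zero. Otherwise the polynomial identity $f_\la^{k+q}(\om)=f_\la^k(\om)$ would hold for all $\la$, whereas $\om$ escapes for large $\la$. Thus
$$
\xi(\la,0)=A(\la-\la_0)^d+\dots\qquad\text{with }A\ne0,\ d\ge1 .
$$

For large $n$ put $p=k+nq$ and $R=|\mu_0|^n$. Choose $\eta_n$ with $\eta_n^d=\mu_0^{-n}$ and write $\la=\la_0+\eta_n\gamma$. Since $(\mu(\la)/\mu_0)^n\to1$, we have
\begin{equation}\label{Fn}
\begin{aligned}
F_n(\gamma,u)&:=f_\la^{p-1}\bigl(f_\la(\om)+\mu_0^{-n}u\bigr)\\
&\phantom{:}=\psi_\la\bigl(\mu(\la)^n\,\xi(\la,\mu_0^{-n}u)\bigr)\longrightarrow\psi_{\la_0}(A\gamma^d+Bu)
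\end{aligned}
\end{equation}
locally uniformly on $\C^2$. The point $\om$ lies in $J_{\la_0}$ and is not postcritical. Hence there is $x_0\ne0$ with $\psi_{\la_0}(x_0)=\om$ and $\psi_{\la_0}'(x_0)\ne0$. Fix $\gamma_0$ with $A\gamma_0^d=x_0$.

Write $f_\la(\om+x)=f_\la(\om)+\kappa(\la)x^2(1+O(x))$, where $\kappa(\la)\neq0$. For $\gamma$ in a small disc about $\gamma_0$ define
$$
\sg=\bigl(\kappa(\la)\,\mu_0^n\,\partial_uF_n(\gamma,0)\bigr)^{-1},\qquad b=\frac{F_n(\gamma,0)-\om}{\sg}.
$$
By \eqref{Fn}, $\mu_0^n\sg$ converges to a function without zeros, so that $|\sg|\asymp1/R$. Also $\mu_0^{-n}b$ converges to a function with a simple zero at $\gamma_0$. For large $n$ we may therefore use $b\in D(b_0,1)$ as the parameter. Then $\la$ and $\sg$ are holomorphic functions of $b$, and $\la\to\la_0$ uniformly as $n\to\infty$.

In the coordinate $z=\om+\sg w$ the map $f_\la^p$ becomes
$$
Q(w)=\sg^{-1}\bigl(f_\la^p(\om+\sg w)-\om\bigr).
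$$
We insert $u=\mu_0^n\kappa\sg^2w^2(1+O(\sg w))$, which has modulus $\asymp|w|^2/R$, into the Taylor expansion of $F_n$. For a small constant $r_1>0$ this gives
\begin{equation}\label{Q}
Q(w)=b+w^2(1+E(w)),\qquad|E(w)|\preceq\frac{|w|+|w|^2}{R}\qquad\text{for }|w|\le2r_1\sqrt R .
\end{equation}
In particular $Q-P_b\to0$ locally uniformly. We take $r_1$ so small that $|E|\le1/100$ on this disc, and we set
$$
U=D(0,r_1\sqrt R).
$$
By Cauchy's estimate $|wE'(w)|\le1/100$ on $U$. So $Q=b+\chi^2$, where $\chi(w)=w\sqrt{1+E(w)}$ satisfies $|\chi'-1|\le1/50$ on $U$. It follows that $Q$ is at most two-to-one on $U$, that it is injective on every disc $D(v,|v|/2)\subset U$, and that
\begin{equation}\label{Q'}
|w|\le|Q'(w)|\le3|w|\qquad\text{for }w\in U .
\end{equation}

\subsection{Choice of the parameter}
The critical orbit of $P_{b_0}$ escapes. We now arrange that the critical orbit of $Q$ follows it up to the scale of the original Julia set and lands there on a repelling cycle.

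Fix a repelling periodic point $y_0\ne\om$ of $f_{\la_0}$ close to $\om$, with continuation $y(\la)$. If it is close enough, then $(y(\la)-\om)/\sg-b$ has modulus $\asymp R$ and at most $r_1^2R/100$. Taking a square root and applying $\chi^{-1}$, we obtain a holomorphic function $\hat y(b)$ on $D(b_0,1)$ with
\begin{equation}\label{yhat}
Q(\hat y(b))=\frac{y(\la)-\om}{\sg},\qquad|\hat y(b)|\asymp\sqrt R,\qquad|\hat y(b)|\le\frac{r_1}5\sqrt R .
\end{equation}

Let $\Phi$ be the conformal map from $\C\setminus\M$ onto the exterior of the unit disc given by the B\"ottcher coordinate of the critical value \cite{dh}. The points $v_j^0=P_b^j(0)$ satisfy
$$
v_j^0=\Phi(b)^{2^{j-1}}(1+o(1))\qquad\text{as }j\to\infty,
$$
uniformly for $b$ near $b_0$. For each large integer $L$ put $T_L=\Phi(b_0)^{2^{L-1}}$ and choose $n$ with $\sqrt R\asymp|T_L|$. From now on we only use these values of $n$. Notice that
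\begin{equation}\label{L}
L=O(\log\log R).
\end{equation}
Passing to a subsequence, we may assume that $\hat y(b_0)/T_L\to\theta\ne0$.

Write $b=b_0+2^{1-L}\zeta$, and let $\zeta$ range over a fixed disc containing a solution of $\exp(\zeta\Phi'(b_0)/\Phi(b_0))=\theta$. Uniformly on this disc,
\begin{equation}\label{conv}
\frac{v_L^0}{T_L}\longrightarrow\exp\Bigl(\zeta\,\frac{\Phi'(b_0)}{\Phi(b_0)}\Bigr),\qquad\frac{\hat y(b)}{T_L}\longrightarrow\theta .
\end{equation}
The second limit holds because $\hat y/T_L$ is bounded and holomorphic on $D(b_0,1)$.

We compare $v_j^0$ with $v_j=Q^j(0)$. The numbers $|v_j^0|$, $j\ge1$, are bounded away from zero, and therefore $|v_j^0|^2\preceq|v^0_{j+1}|$. In particular $|v_j^0|\preceq R^{1/4}$ for $j<L$. Put $e_j=v_j/v_j^0-1$, so that $e_1=0$. As long as $|e_j|\le1$ and $j<L$, formula \eqref{Q} gives
$$
|e_{j+1}|=\frac{|v_j^0|^2}{|v_{j+1}^0|}\,\bigl|(1+e_j)^2(1+E(v_j))-1\bigr|\le C\bigl(|e_j|+R^{-1/2}\bigr).
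$$
By induction and \eqref{L},
$$
\max_{1\le j\le L}|e_j|\le(\log R)^{O(1)}R^{-1/2}\longrightarrow0 .
$$
So \eqref{conv} also holds with $v_L$ in place of $v_L^0$. Since $\Phi'(b_0)\ne0$, Hurwitz's theorem provides, for large $L$, a value of $\zeta$ for which $v_L=\hat y(b)$.

Let $\la_n$ be the corresponding parameter. From now on $\la=\la_n$, and $Q$ is the corresponding map. We have $f_\la^{(L+1)p}(\om)=y(\la)$ and
\begin{equation}\label{vj}
1\preceq|v_j|\le\frac{r_1}5\sqrt R,\qquad|v_j|^2\preceq|v_{j+1}|\qquad\text{for }1\le j\le L .
\end{equation}
The case $j=L$ follows from \eqref{yhat}. We have $\partial_uF_n(\gamma,0)\ne0$ and $Q'(v_j)\ne0$ for $1\le j\le L$, so the orbit of $f_\la(\om)$ contains no critical point. Thus $\la_n$ is Misiurewicz.

Finally $b\to b_0$, so $Q\to P_{b_0}$ locally uniformly. By Fact~\ref{f1} the Julia set of $P_{b_0}$ continues to an expanding invariant set of $Q$ whose dimension tends to $\tau$. In the coordinate $z$ this is an expanding invariant set of $f_\la^p$, and the union of its images is one for $f_\la$. This proves part (a) of Proposition~\ref{main}.

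\subsection{Tightness at the critical point}
Let $m$ and $t\in I$ be as in part (b), and let $\tm$ be the measure $m$ written in the coordinate $w$. Formula \eqref{basic} and Observation~\ref{fold} apply to $\tm$ and $Q$. No constant below depends on $n$, $m$ or $t\in I$.

We begin with the annuli outside $U$. As in \cite{mu}, they are pulled back along the expanding singular orbit.

\begin{lem}\label{l1}
For small $r$ we have $m\bigl(D(\om,r)\setminus(\om+\sg U)\bigr)\preceq r^t$.
\end{lem}

\begin{proof}
On a fixed neighborhood of $f_\la(\om)$ the map $f_\la^{k-1}$ is injective, with derivative $\asymp1$. Moreover $|f_\la^k(\om)-a(\la)|\preceq|\xi(\la,0)|\preceq1/R$. By Observation~\ref{rep},
$$
m(D(f_\la(\om),s))\preceq(s+1/R)^t
$$
for small $s$. The disc $\om+\sg U$ has radius $\asymp R^{-1/2}$. It remains to apply Observation~\ref{fold} to $f_\la$, with $r_+=r$ and with $r_-$ equal to half of this radius.
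\end{proof}

We must now show that $\tm(U)\to0$. Fix $s_1$ so large that $2s_1^{-t}\le1/2$ for $t\in I$ and that $|Q(w)|\ge|w|$ on
$$
U^+=\{w\in U:|w|\ge s_1\}.
$$
On this set the iterates of $Q$ behave like high powers of $w$, and it plays the role of the tract.

\begin{lem}\label{l2}
$\tm(U^+)\preceq R^{-t/4}$.
\end{lem}

\begin{proof}
If $w\in U^+$ and $Q(w)\notin U$, then $|w|\succeq R^{1/4}$. By \eqref{basic} and \eqref{Q'} these points form a set of measure $\preceq R^{-t/4}$. The other points of $U^+$ are mapped into $U^+$. They form a set of measure at most $2s_1^{-t}\tm(U^+)\le\frac12\tm(U^+)$.
\end{proof}

\begin{lem}\label{l3}
For every fixed $\e>0$ and all large $n$ we have $\tm(D(0,R^{-\e}))\preceq R^{-t}$.
\end{lem}

\begin{proof}
By \eqref{Q'} and \eqref{vj} there is a constant $A_0>1$ with the following property. For $1\le j\le L$ and $\eta\le1/2$, the map $Q$ is injective on $D(v_j,\eta|v_j|)$ and sends this disc into $D(v_{j+1},A_0\eta|v_{j+1}|)$. Hence $Q^L$ is injective on $D(v_1,2r_*)$, where
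$$
r_*=\tfrac14|v_1|A_0^{-L}\ge(\log R)^{-O(1)}
$$
by \eqref{L}. Put $\Lambda=|(Q^L)'(v_1)|$. The point $v_{L+1}$ represents the repelling periodic point $y(\la)$. Koebe's theorem and Observation~\ref{rep} give, for $r\le r_*$,
$$
\tm(D(v_1,r))\preceq\Lambda^{-t}\,\tm\bigl(D(v_{L+1},C\Lambda r)\bigr)\preceq\Lambda^{-t}\bigl(\Lambda r|\sg|\bigr)^t\asymp R^{-t}r^t .
$$
For large $n$ we have $3R^{-2\e}\le r_*$. So Observation~\ref{fold} applies to $Q$ with $r_-=0$, $r_+=R^{-\e}$ and $\Theta\asymp R^{-t}$. Since $\tm(\{0\})=0$, the lemma follows.
\end{proof}

Let $G$ be the Green function of $P=P_{b_0}$.

\begin{lem}\label{l4}
For every fixed $s>0$ we have $\tm(U\cap\{G\ge s\})\to0$ as $n\to\infty$, uniformly in $m$ and $t$.
\end{lem}

\begin{proof}
By Lemma~\ref{l2} it suffices to treat the compact set $X=\{|w|\le s_1,\ G(w)\ge s\}$. There is $j_1\ge1$ with $|P^{j_1}|>2s_1$ on $X$. Hence $|Q^{j_1}|>s_1$ on $X$ for large $n$. Put $\delta=R^{-1/(8j_1)}$.

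Every $w\in X$ has a first time $j\le j_1$ at which $Q^j(w)\in U^+\cup D(0,\delta)$. Before this time its orbit stays in $\{\delta\le|w|<s_1\}$, and so $|(Q^j)'(w)|\ge\delta^{j_1}$. By \eqref{basic} and Lemmas~\ref{l2} and~\ref{l3},
$$
\tm(X)\le\sum_{j=0}^{j_1}2^j\delta^{-j_1t}\,\tm\bigl(U^+\cup D(0,\delta)\bigr)\preceq R^{t/8}R^{-t/4}\longrightarrow0 .\qedhere
$$
\end{proof}

The threshold has not been used so far. It enters in the last step.

\begin{lem}\label{l5}
We have $\tm(U)\to0$ as $n\to\infty$, uniformly in $m$ and $t$.
\end{lem}

\begin{proof}
Fix $0<s_0<G(0)$ and put $N=\{G\le s_0\}$. This set contains no critical value of an iterate of $P$. The map $P$ is expanding on its Julia set, which has dimension $\tau$, and $t_0=\min I>\tau$. By Bowen's formula \cite{ru} there is $l\ge1$ such that $|(P^l)'|>2$ on $P^{-l}(N)$ and
$$
\sum_{P^l(w)=y}|(P^l)'(w)|^{-t_0}\le\frac14\qquad\text{for all }y\in N .
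$$
Put $N'=\{G<2^{-l-1}s_0\}$, so that $P^l(\overline{N'})\subset\{G\le s_0/2\}$. We know that $Q^l\to P^l$ near $P^{-l}(N)$, where $P^l$ is an unbranched covering. So for large $n$ we have $Q^l(N')\subset N$ and
$$
\sum_{w\in N',\ Q^l(w)=y}|(Q^l)'(w)|^{-t}\le\frac12\qquad\text{for all }y\in N,\ t\in I .
$$
By \eqref{basic}, $\tm(N')\le\frac12\tm(N)$, that is, $\tm(N')\le\tm(N\setminus N')$. Consequently $\tm(U)\le2\,\tm(U\setminus N')$, and this tends to $0$ by Lemma~\ref{l4}.
\end{proof}

Lemmas~\ref{l1} and~\ref{l5} give part (b) for small $r$. For the other values of $r$ it is trivial. The proof of Proposition~\ref{main} is complete.

\subsection{Limits of dimensions and of measures}

\begin{cor}\label{cor}
Let $\la_n\to\la_0$ be the parameters of Proposition~\ref{main}, and assume that $h(\la_0)<\tau<2$.
\begin{itemize}
\item[(a)] $h(\la_n)\to\tau$.
\item[(b)] In the quadratic family, $m_{\la_n}\to\nu^\om_{\la_0,\tau}$ weakly.
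\item[(c)] In the cubic family, $\nu^1_{\la_n,t}(\{1\})\to\nu^1_{\la_0,t}(\{1\})$ for every $t>\tau$.
\end{itemize}
\end{cor}

\begin{proof}
Suppose that (a) fails. By Proposition~\ref{main}(a), along a subsequence $h(\la_n)\to t\in(\tau,2]$ and $m_{\la_n}\to m$. By Lemma~\ref{limit} the measure $m$ is $t$--conformal for $f_{\la_0}$. The measures $m_{\la_n}$ are atomless, so Proposition~\ref{main}(b) shows that $m(\{\om\})=0$. In the cubic family \eqref{one} shows that $m(\{1\})=0$ as well. Since $t>h(\la_0)$, this contradicts Observation~\ref{atomic}.

In (b), every weak limit is $\tau$--conformal for $f_{\la_0}$. By Observation~\ref{atomic} the only such measure is $\nu^\om_{\la_0,\tau}$.

In (c), the measures $\nu^1_{\la_n,t}$ are defined for large $n$ by (a), and they have no atom at $\om$. By Proposition~\ref{main}(b) neither has any of their weak limits. Observation~\ref{atomic} then shows that they converge to $\nu^1_{\la_0,t}$. By \eqref{one} the masses at the point $1$ converge too.
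\end{proof}

\section{A conical measure of dimension zero}

In this section we prove Theorem~\ref{thmA}, and $f_\la(z)=z^2+\la$. Fix a Misiurewicz parameter $\la_*$, a small open disc $\Delta$ about it, and a nonempty open interval $I\subset(h(\la_*),2)$. We shall find a parameter $\la\in\overline\Delta$ as in the theorem with $h\in I$. This also gives the two density statements, because Misiurewicz parameters are dense in $\partial\M$ and $h(-2)=1$.

\subsection{Passages to a fixed large scale}
For $\rho>0$ and $N\ge1$ let $C_N$ be the set of pairs $(\la,z)$ with the following property. For some $n\ge N$ and some $\rho'>\rho$, the map $f_\la^n$ sends a neighborhood of $z$ biholomorphically onto $D(f_\la^n(z),\rho')$. Inverse branches persist on slightly smaller discs under perturbation, so $C_N$ is open in $\C^2$. Put $C_N(\la)=\{z:(\la,z)\in C_N\}$.

\begin{lem}\label{rho}
If $\Delta$ and $\rho$ are small enough, then $m_\la(C_N(\la))=1$ for every Misiurewicz parameter $\la\in\Delta$ and every $N$.
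\end{lem}

\begin{proof}
Choose one point on each of two different repelling cycles of $f_{\la_*}$. Let $a$ be the continuation of either point, and let $q$ be its period. If $\Delta$ and $\rho$ are small, then for all $\la\in\Delta$ the branch $\phi$ of $f_\la^{-q}$ that fixes $a$ is defined and uniformly contracting on $D(a,4\rho)$.

Let $\la\in\Delta$ be Misiurewicz. Its postcritical set is finite and contains only one cycle. So for one of the two choices of $a$, and for large $i$, the topological disc $\phi^i(D(a,4\rho))$ misses the postcritical set. By Fact~\ref{f3} and Birkhoff's theorem, $m_\la$--almost every $z$ satisfies $f_\la^n(z)\in\phi^i(D(a,\rho))$ for infinitely many $n$. For each such $n$, the map $f_\la^{n+iq}$ sends a neighborhood of $z$ biholomorphically onto $D(a,4\rho)$. This disc contains $D(f_\la^{n+iq}(z),3\rho)$.
\end{proof}

We fix such $\Delta$ and $\rho$.

\subsection{The category argument}
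Call a triple $(\la,h(\la),m_\la)$ \emph{basic} if $\la\in\Delta$ is Misiurewicz. Let $\mathcal Z$ be the closure of the set of basic triples, with the weak topology on measures. It is a compact metrizable space. By Lemma~\ref{limit}, for every $(\la,t,m)\in\mathcal Z$ the measure $m$ is $t$--conformal for $f_\la$. Moreover $\la\in\partial\M$.

\begin{lem}\label{dense}
The triples $(\la,t,m)$ in which $m$ is purely atomic are dense in $\mathcal Z$.
\end{lem}

\begin{proof}
Let $(\la_0,h(\la_0),m_{\la_0})$ be basic. By Corollary~\ref{cor}(a) and (b), the triple $(\la_0,\tau,\nu^\om_{\la_0,\tau})$ belongs to $\mathcal Z$ for every $\tau\in(h(\la_0),2)$. Let $\tau$ decrease to $h(\la_0)$. Every weak limit of these measures is $h(\la_0)$--conformal, and so it equals $m_{\la_0}$ by Fact~\ref{f3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
For $N\ge1$ we define three sets of triples $(\la,t,m)\in\mathcal Z$.
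\begin{itemize}
\item $\mathcal A_N$ consists of those with $m(C_N(\la))>1-1/N$.
\item $\mathcal B_N$ consists of those for which $K_\la$ is covered by finitely many open discs whose radii satisfy $\sum r_i^{t+1/N}<1/N$.
\item $\mathcal C_N$ consists of those for which there is a finite union $Y_N$ of open discs, whose radii satisfy $\sum\varphi(2r_i)<2^{-N}$, with $m(Y_N)>1-2^{-N}$.
\end{itemize}
The measure of an open set is lower semicontinuous in the weak topology, and $m(C_N(\la))=(\delta_\la\times m)(C_N)$. Hence $\mathcal A_N$ and $\mathcal C_N$ are open. The set $\mathcal B_N$ is open because $K_\la$ is upper semicontinuous.

By Lemma~\ref{rho} and Fact~\ref{f3}, the sets $\mathcal A_N$ and $\mathcal B_N$ contain all basic triples. The set $\mathcal C_N$ contains all triples with purely atomic measure. By Lemma~\ref{dense}, all these sets are therefore dense.

The open set of triples with $t\in I$ is nonempty, by Corollary~\ref{cor}(a) applied to $\la_*$. By Baire's theorem it contains a triple $(\la,t,m)$ that lies in every $\mathcal A_N$, $\mathcal B_N$ and $\mathcal C_N$. We check that this triple has the required properties.

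Membership in all $\mathcal B_N$ gives $\HD(K_\la)\le t<2$. In particular $K_\la$ has no interior, and so $K_\la=J_\la$. The sets $C_N(\la)$ decrease with $N$, so membership in all $\mathcal A_N$ gives $m(C_N(\la))=1$ for every $N$. Thus $m$--almost every point is conical. Lemma~\ref{conical} now yields (a), and it also shows that
$$
t=h(\la)\le\HD(J_\la)\le t .
$$
Finally put $Y=\bigcup_{N_0}\bigcap_{N\ge N_0}Y_N$. By the Borel--Cantelli lemma $m(Y)=1$. Each set $\bigcap_{N\ge N_0}Y_N$ has zero $\cH^\varphi$--measure, by the definition of $\mathcal C_N$. This proves (b).
\end{proof}

\section{Atoms and non-uniqueness}

We now turn to the family $f_\la(z)=\la z(z-1)^2$. Here the exponent $t$ is kept fixed, and we raise the hyperbolic dimension up to $t$ from below. The threshold always stays under $t$, so no mass of the measure $\nu^1_{\la,t}$ is lost to the free critical point.

\begin{proof}[Proof of Theorem~\ref{thmB}]
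Fix $t\in(1,2)$. Since $h(9)=1<t$, the number $\e_0=\frac12\nu^1_{9,t}(\{1\})$ is defined and positive. Let $\mathcal G$ be the set of Misiurewicz parameters $\la\in D(9,1)$ with
$$
h(\la)<t\qquad\text{and}\qquad\nu^1_{\la,t}(\{1\})>\e_0 .
$$
Then $9\in\mathcal G$. Let $\mathcal Y$ be the closure of $\mathcal G$ in $\C$.

The set $\{\la\in\mathcal Y:h(\la)>t-1/N\}$ is open in $\mathcal Y$ by Fact~\ref{f1}. To see that it is dense, take $\la_0\in\mathcal G$ and choose $\tau$ with
$$
\max\{h(\la_0),\,t-1/N\}<\tau<t .
$$
By Corollary~\ref{cor}(a) and (c), the parameters $\la_n\to\la_0$ of Proposition~\ref{main} eventually belong to $\mathcal G$ and satisfy $h(\la_n)>t-1/N$.

Consider also the set of $\la\in\mathcal Y$ for which $K_\la$ is covered by finitely many open discs with $\sum r_i^{t+1/N}<1/N$. It is open, and it contains $\mathcal G$ by Fact~\ref{f3}. By Baire's theorem some $\la\in\mathcal Y$ lies in both sets for every $N$. For this parameter
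$$
t\le h(\la)\le\HD(J_\la)\le\HD(K_\la)\le t .
$$
This proves (a), and it shows that $K_\la=J_\la$.

Choose $\la_j\in\mathcal G$ converging to $\la$. Passing to a subsequence, we may assume that $\nu^1_{\la_j,t}\to m'$ and $\nu^\om_{\la_j,t}\to m$ weakly. Both limits are $t$--conformal measures on $J_\la$ by Lemma~\ref{limit}. We have $m'(\{1\})\ge\e_0$. On the other hand $\nu^\om_{\la_j,t}(\{1\})=0$, and so \eqref{one} gives $m(\{1\})=0$.

Let $O=\bigcup_{n\ge0}f_\la^{-n}(1)$. Since $f_\la(1)=0$ is fixed, we have $f_\la^{-1}(O)=O\setminus\{1\}$. No point of $O\setminus\{1\}$ is critical, for otherwise conformality would force $m'(\{1\})=0$. Hence $m(\{1\})=0$ implies $m(O)=0$. Since $f_\la'(1)=0$, the normalized restriction of $m'$ to $O$ is again $t$--conformal. It is purely atomic and it is singular with respect to $m$. This proves (b).
\end{proof}

\end{document}
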